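\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\q}{\mathfrak{q}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\newtheorem*{mainthm}{Theorem \ref{main}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{A weak Mordell--Weil theorem for zero-cycles on products of two elliptic curves}
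\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E_1,E_2$ be geometrically non-isogenous elliptic curves over a number field, with non-integral $j$-invariants. Assuming that their Tate--Shafarevich groups are finite over every finite extension, we prove that $\CH_0(E_1\times E_2)/p^r$ is finite for all but finitely many primes $p$. The same follows for the associated Kummer K3 surface. The proof combines a moving lemma with Poitou--Tate duality for dihedral twists of the two curves.
\end{abstract}

\tableofcontents

\section{Introduction}
For an abelian variety over a number field, descent combines local conditions into a finite Selmer group. Applied to a Jacobian, it gives the weak Mordell--Weil theorem.

\begin{thmx}\label{mw}
If $X$ is a smooth projective curve over a number field, then $\CH_0(X)/n$ is finite for all $n\ge1$.
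\end{thmx}

The conjectures of Bass and Bloch predict that $\CH_0(X)$ is finitely generated in every dimension, so Theorem \ref{mw} should hold for surfaces as well. The obstacle is the Albanese kernel. To our knowledge, the finiteness of $\CH_0(X)/p$ has not been established for any surface of positive geometric genus over a number field and any prime $p$, even assuming the finiteness of Tate--Shafarevich groups.

Our starting point is the duality of Artusa \cite{Art} for $1$-motives over $p$-adic fields. That theory, like the one of Geisser and Morin \cite{GM}, takes values in locally compact groups of finite ranks, on which multiplication by $p$ has finite kernel and cokernel. The first coefficients beyond $1$-motives are tensor products of two of them, and the Albanese kernel of $E_1\times E_2$ is the group of points of such a tensor product \cite{RS,KY}. We prove the finiteness of the cokernel for this group over a number field.

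\begin{mainthm}
Let $E_1,E_2$ be elliptic curves with non-integral $j$-invariants over a number field $F$. Assume that their Tate--Shafarevich groups are finite over every finite extension of $F$. Let $p\ge5$ be a prime such that
\begin{enumerate}[(i)]
\item both curves have good reduction above $p$;
\item the image of $G_F$ in $\GL(E_1[p])\times\GL(E_2[p])$ consists of all pairs with equal determinants.
\end{enumerate}
Then $\CH_0(E_1\times E_2)/p^r$ is finite for all $r$.
\end{mainthm}

If the curves are not geometrically isogenous, (i) and (ii) hold for almost all $p$. This covers, for instance, any two non-isogenous semistable curves over $\Q$. The conclusion passes to all surfaces dominated by $E_1\times E_2$, including its Kummer surface (Corollary \ref{k3}).

The theorem is conditional on the Tate--Shafarevich conjecture for the two curves, and on no other conjecture. It does not treat self-products or the finitely many excluded primes, and it does not bound the divisible subgroup of $\CH_0$.

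\subsection{Relation with previous work}
The general finiteness results over number fields concern torsion. The basic one is due to Colliot-Th\'el\`ene, Raskind and Salberger (see \cite{CTR}).

\begin{thmx}\label{ctr}
If $X$ is a smooth projective surface over a number field with $H^2(X,\mathcal O_X)=0$, then the torsion subgroup of $\CH_0(X)$ is finite.
\end{thmx}

Together with Bloch's conjecture on surfaces of geometric genus zero, this gives finite generation for those surfaces. In positive geometric genus, Langer and Saito \cite{LS} bound the $p$-primary torsion for certain self-products of elliptic curves. Gazaki and Love \cite{GLo} and Ramakrishnan \cite{Ram} study the cycles built from rational points of elliptic curves. The quotient $\CH_0/p$ involves points over all number fields at once, and these results do not bound it. Over local fields, Raskind and Spiess \cite{RS} prove the following.

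\begin{thmx}\label{rs}
The Albanese kernel of a product of elliptic curves with good ordinary or split multiplicative reduction over a $p$-adic field is the sum of a finite group and a divisible group.
\end{thmx}

Gazaki and Leal \cite{GLe} allow one supersingular factor. The mechanism goes back to Tate's work on $K_2$ \cite{Tate}: a symbol $\{a,b\}$ vanishes modulo $p$ if $b$ is a trace from a field over which $a$ is divisible by $p$. Over a number field this fails, because $b$ may be a trace everywhere locally without being a trace. We replace $a$ and $b$ by congruent points on twists for which this obstruction vanishes.

Producing points from a small Selmer group and the finiteness of the Tate--Shafarevich group is Swinnerton-Dyer's method \cite{CSS}; see also \cite{CTSS} for recent work on zero-cycles on surfaces dominated by products of curves. We cut down Selmer groups by transverse conditions in the manner of Mazur and Rubin \cite{MR04,MR10}, and we use their parity theorem for dihedral twists \cite{MR07}.

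\subsection{Outline}
In Section \ref{sec:symbols} we define symbols on twists by characters of order $p$. They give a finite filtration $\TT^0\supset\dots\supset\TT^{2p-2}=0$ of the Albanese kernel modulo $p$. Section \ref{sec:local} contains the local finiteness we need, including the supersingular case.

In Section \ref{sec:moving} we show that, on a subgroup of finite index of $\TT^j$, every element is a multiple of a single \emph{generic} symbol (Propositions \ref{index} and \ref{generic}). In Section \ref{sec:selmer} we attach to a generic symbol a twist on which the required points and traces exist (Proposition \ref{points}). Only this section uses Tate--Shafarevich groups. In Section \ref{sec:final} we deduce that generic symbols lie in $\TT^{j+1}$, which proves the theorem.

\subsection{Preliminaries and notation}
We write $G_L$ for the absolute Galois group of $L$ and $L_\theta$ for the field cut out by a character $\theta$. We write $E^\alpha$ for the twist of $E$ by a quadratic character $\alpha$.

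\subsubsection{Symbols}
For elliptic curves $A,B$ over a field $k$ of characteristic $0$ we have
\[\CH_0(A\times B)=\Z\oplus A(k)\oplus B(k)\oplus T(A,B).\]
The Albanese kernel $T(A,B)$ is generated by the push-forwards $\{a,b\}_L$ of $[a,b]-[a,0]-[0,b]+[0,0]$, where $L/k$ is finite, $a\in A(L)$ and $b\in B(L)$. These symbols are biadditive and satisfy the projection formula in each variable. There is a similar decomposition, with multi-additive symbols, for any number of factors \cite{RS}.

\subsubsection{Selmer groups}
Let $W$ be the $p$-torsion of an elliptic curve over a number field $L$. A Selmer structure on $W$ is self-dual if its local conditions are Lagrangian for the Tate pairing. We use the following consequences of Poitou--Tate duality.
\begin{enumerate}[(S1)]
\item If a self-dual structure is relaxed at a place $q$, the resulting Selmer group has Lagrangian image in $H^1(L_q,W)$.
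\item If the condition $\mathcal F_q$ is replaced by another Lagrangian $\mathcal G_q$, the dimension of the Selmer group changes by $\dim\mathcal F_q/(\mathcal F_q\cap\mathcal G_q)$ modulo $2$ \cite[Theorem 1.4]{MR07}.
\end{enumerate}
We also use the Greenberg--Wiles formula, which compares a Selmer group with its dual \cite[Theorem 8.7.9]{NSW}.

\subsubsection{Parity}
For an abelian variety $G$ over $L$ and a character $\theta:G_L\to\Z/p$, let $G^{(\theta)}$ be the twist by $\theta$ of the kernel of the sum $G^p\to G$. Here $\Z/p$ permutes the factors cyclically. If $\theta\ne0$, this is the kernel of the trace $\mathrm{Res}_{L_\theta/L}G\to G$.

Let $E/L$ be an elliptic curve whose Tate--Shafarevich group is finite over every finite extension.
\begin{enumerate}[(P1)]
\item The root number of $E/L$ is $(-1)^{\mathrm{rk}\,E(L)}$ \cite[Theorem 1.2]{DD}. If $E(L)[p]=0$, then $\dim\Sel_p(E/L)\equiv\mathrm{rk}\,E(L)\pmod 2$ by the Cassels pairing.
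\item Let $L'/L$ be quadratic, and let $\theta:G_{L'}\to\Z/p$ be a non-zero character on which $\Gal(L'/L)$ acts by $-1$. Suppose that $\theta$ is trivial at the bad places and above $p$, and is ramified only at places split over $L$. If $E(L')$ has odd rank, then $E^{(\theta)}(L')$ has positive rank.
\end{enumerate}
Statement (P2) follows from \cite[Theorem A]{MR07}. Indeed, the local constants vanish where $\theta$ is unramified, and they agree at conjugate places \cite[Lemmas 5.1 and 5.5, Corollary 5.3]{MR07}.

\section{Symbols on cyclic twists}\label{sec:symbols}
We fix $F,E_1,E_2,p$ as in Theorem \ref{main}.

\subsection{Choice of the base field}
Consider the subgroup
\[H=\left\{(g_1,g_2):\ g_1=\begin{pmatrix}\pm1&*\\0&1\end{pmatrix},\ \det g_2=\det g_1\right\}\]
of the image of $G_F$. It has index prime to $p$. Both curves acquire good or split multiplicative reduction over local extensions of degree $2^a3^b$. By weak approximation, the fixed field of $H$ has a totally imaginary extension $k$, of degree prime to $p$, over which they have such reduction everywhere. We take this extension totally ramified at an auxiliary place, so that $G_k$ still has image $H$. The mod $p$ cyclotomic character $\varepsilon$ of $k$ is then quadratic.

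Choose a set $S_0$ of one or two places of $k$ such that each $E_i$ is multiplicative at exactly one place of $S_0$: take a common multiplicative place if there is one. Choose quadratic characters $\omega,\eta$ of $G_k$ such that
\begin{enumerate}[(a)]
\item the map $G_k\to\{\pm1\}^2\times H$ given by $\omega$, $\eta$ and the torsion points is onto;
\item for $v\in S_0$ we have $\omega_v\neq1$, $\eta_v\notin\{1,\omega_v\}$ and $\varepsilon_v\in\{1,\omega_v\}$;
\item $\omega$ and $\eta$ are trivial at the other multiplicative places and above $p$.
\end{enumerate}
Let $k_1$ be the field cut out by the map in (a), and put $K=k_\omega$. Let $S$ be the set of finite places of $k$ which divide $p$, are bad for $E_1$ or $E_2$, or ramify in $k_1$. We set
\[A=E_1^\eta,\qquad B=E_2^\eta,\qquad \TT=T(A,B)/p.\]
The automorphism $(-1,-1)$ acts trivially on symbols. So $\TT$ and $T(E_{1,k},E_{2,k})/p$ are both the Galois invariants of the same group over $k_\eta$. The second group maps onto $T(E_1,E_2)/p$. Hence it is enough to prove that $\TT$ is finite.

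The module $A[p]$ is a non-split extension
\[0\to\ell\to A[p]\to\ell'\to0,\]
where $G_k$ acts by $\eta\varepsilon$ on $\ell$ and by $\eta$ on $\ell'$.

\subsection{The filtration}
Let $\Gamma$ be the \'etale $k$-group $\F_p(\omega)$, and let $I$ be the augmentation ideal of $\Z[\Gamma]$. Put $\bA=A\otimes I$ and $\bB=B\otimes I$. A geometric point of $\bA$ is a family $(x_\gamma)_{\gamma\in\Gamma}$ of points of $A$ with sum zero, and $\Gamma$ acts by translating the indices. Over $K$ we have $\Gamma=\Z/p$. Its generator $\zeta$ then defines an action of the ring $\Z[\zeta]$ of $p$th cyclotomic integers. We set $\lambda=\zeta-1$.

For a cocycle $\chi:G_L\to\Gamma$, we denote by $V_\chi$ the twist of a $\Gamma$-variety $V$. Let $x\in\bA_\chi(L)$ and $y\in\bB_\chi(L)$. The cycle $\sum_\gamma[x_\gamma,y_\gamma]$ is defined over $L$. We write
\[\langle x,y\rangle_{L,\chi}\in\TT\]
for the component of its push-forward in $\TT$. This is the symbol $\{x,y\}$ over the \'etale algebra of the torsor defined by $\chi$. Hence it is biadditive and satisfies the projection formula. If $L\supset K$, we also have $\langle\zeta x,\zeta y\rangle=\langle x,y\rangle$.

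Let $T'\subset T_pA$ be the inverse image of $\ell$. The lattices
\[\Lambda_{2i}=T_pA\otimes I^{i+1},\qquad \Lambda_{2i+1}=T'\otimes I^{i+1}+\Lambda_{2i+2}\]
define a tower of $\Gamma$-equivariant $k$-isogenies of degree $p$
\[\cdots\to\bA^2\to\bA^1\to\bA^0=\bA.\]
The isogeny $\bA^{2i+2}\to\bA^{2i}$ has kernel $A[p]\otimes\omega^{i+1}$. The group $\Gamma$ acts trivially on this kernel, so twisting does not change it. Over $K$, this isogeny is isomorphic to $\lambda:\bA\to\bA$. Choosing a basis of $I^{i+1}$ adapted to $I^{i+2}$, we see that each $\bA^j_K$ is a product of elliptic curves isogenous to $A$. For a point of $\bA^j_\chi$, we form symbols with its image in $\bA_\chi$.

\begin{defn}
A \emph{triple of level $j$} over a finite extension $L/k$ is $(\chi,x,y)$, where $\chi:G_L\to\Gamma$ is a cocycle whose class is trivial at all places above $S$, $x\in\bA^j_\chi(L)$ and $y\in\bB_\chi(L)$. We let $\TT^j\subset\TT$ be the subgroup generated by the symbols of all triples of level $j$.
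\end{defn}

\begin{lem}\label{ends}
We have $\TT^0=\TT$ and $\TT^{2p-2}=0$.
\end{lem}
\begin{proof}
The symbols $\{a,b\}_L$ with $L\supset K$ generate $\TT$. For $\chi=0$, $x=(a,-a,0,\dots,0)$ and $y=(0,-b,b,0,\dots,0)$, we have $\langle x,y\rangle=\{a,b\}_L$. The second assertion follows from $I^p=pI$.
\end{proof}

\section{Local finiteness}\label{sec:local}
\begin{prop}\label{local}
Let $P=C_1\times\dots\times C_r$ be a product of elliptic curves over a non-archimedean local field $\mathsf k$ of characteristic $0$. If the residue characteristic is $p$, assume that $P$ has good reduction. Then $\CH_0(P)/p$ is finite.
\end{prop}
\begin{proof}
In residue characteristic different from $p$, this holds for all smooth projective varieties (\cite{SS}, \cite[Th\'eor\`eme 3.25]{CT}). So let the residue characteristic be $p$, and let $\pi$ be a uniformiser. Below, $\mathsf k'$ runs over the finite unramified extensions of $\mathsf k$, and $R'$ is its ring of integers.

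Let $Z=\operatorname{Spec}R'[t]/(g)$ with $g$ monic. Every morphism from $Z$ to the smooth model $\mathcal P$ of $P$ extends to a smooth projective $R'$-curve containing $Z$. Indeed, $t$ embeds $Z$ in $\mathcal P\times\mathbb P^1$, and its special fibre has embedding dimension at most $1$. By \cite[Theorem 1.2]{Poo}, this fibre lies on a smooth complete intersection curve of large degree. The equations lift to the ideal of $Z$, because $Z$ is flat.

Rings of integers of finite extensions of $\mathsf k$ have the form of $Z$. On a smooth projective relative curve, every divisor class is a difference of \'etale divisors. Hence unramified points generate $\CH_0(P)$.

The groups $C_i(\mathsf k)/p$ are finite. So it suffices to show, for $r\ge2$, that the group $\Phi$ of $\Z/p$-valued characters of the summand generated by $r$-fold symbols is finite. An element $\phi\in\Phi$ is determined by multi-additive maps $\prod C_i(\mathsf k')\to\Z/p$. Put $C_i^0=C_i$. For $m\ge1$, let $C_i^m(\mathsf k')$ be the kernel of reduction modulo $\pi^m$, identified with the set $\pi^mR'$ by a formal parameter.

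Traces are surjective on $C_i^m$ in unramified extensions, and every point of $C_i$ lies in $pC_i+C_i^1$ over some unramified extension. The projection formula therefore gives the following rule.
\begin{quote}
$(*)$ Suppose $\phi$ vanishes on $\prod C_i^{m_i}(\mathsf k')$ for all $\mathsf k'$. Then it still does after one exponent equal to $1$ is replaced by $0$.
\end{quote}
Let $\Phi_m$ consist of the $\phi$ which vanish whenever one variable lies in $C_i^{m+1}$. We have $\Phi_m=\Phi$ for large $m$, and $\Phi_0=0$ by $(*)$.

Let $m\geq1$ and $\phi\in\Phi_m$. We claim that for $v,w\in R'$, $\alpha\in\pi R'$ and $\beta\in\pi^mR'$, with the other variables fixed,
\begin{equation}\label{swap}
\phi(v\beta,w\alpha,\dots)=-\phi(v\alpha,w\beta,\dots).
\end{equation}
Take $g=t(t-\alpha)(t-\beta)(t-\alpha-\beta)$, and extend the map $t\mapsto(vt,wt,\dots)$ from $Z$ to a curve. On this curve the divisor $[\alpha+\beta]+[0]-[\alpha]-[\beta]$ vanishes modulo $\pi^{m+1}$. By smoothness of the Abel--Jacobi map in large degree, it is equivalent to a difference of two \'etale divisors congruent modulo $\pi^{m+1}$. So $\phi$ kills it. This is \eqref{swap}, since the formal sum of $v\alpha$ and $v\beta$ is $v(\alpha+\beta)$ modulo $\pi^{m+1}$.

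Let $r=2$. By \eqref{swap}, we have $\phi(\pi^mx,\pi y)=-\phi(\pi x,\pi^my)=\phi(\pi^mxy,\pi)$. The function $x\mapsto\phi(\pi^mx,\pi)$ factors through the residue field, and is compatible with traces. It is therefore determined by its restriction to the residue field of $\mathsf k$. If it is zero, then $\phi\in\Phi_{m-1}$ by $(*)$. Thus $\Phi_m/\Phi_{m-1}$ is finite.

Let $r\ge3$. Applying \eqref{swap} to the three pairs among the first three variables shows that $\phi(\pi^mx,\pi y,\pi z,\dots)$ equals its opposite, so it vanishes. By $(*)$ and symmetry, $\Phi_m=\Phi_{m-1}$.
\end{proof}

\section{Moving zero-cycles}\label{sec:moving}
We fix a level $j$, and put $n=p^2$ and $P=\bA^j\times\bB$. Let $U$ be the complement of the $p$ fixed points in the projective space of the regular representation of $\Gamma$. Set
\[Y=(P\times U)/\Gamma,\qquad Y'=\bA^{j+1}\times\bB\times U.\]
The natural map $f:Y'\to Y$ is finite \'etale of degree $n$. The variety $Y$ is smooth, and it is open in a projective variety $\overline Y$ with complement of codimension at least $2$. We fix $o'=(0,0,u_0)\in Y'(k)$ and put $o=f(o')$.

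An $L$-point of $Y$ is given by a cocycle $\chi$, a point $(x,y)\in P_\chi(L)$ and a point $u\in U_\chi(L)$. Each $U_\chi$ is a projective space with a finite set removed, so any two of its rational points are joined by a chain of lines.

Let $R(Y)\subset Z_0(Y)$ be generated by the divisors of functions on proper curves in $Y$. The symbol defines a homomorphism $s:Z_0(Y)\to\TT$. It is obtained by pulling back to $P\times U$ and pushing forward along $(x,y,u)\mapsto(x_0,y_0)$, so it kills $R(Y)$. We have $s(o)=0$.

\begin{defn}
Let $v$ be a finite place of $k$. A point of $Y$ over a finite extension of $k_v$ is \emph{good} if either $v\in S$ and the point lifts to $Y'$, or $v\notin S$ and its class $\chi$ is unramified. A cycle $z\in Z_0(Y)$ is \emph{locally good} if, for every finite $v$, it is congruent modulo $nZ_0(Y_v)+R(Y_v)$ to a cycle supported on good closed points.
\end{defn}

A point which lifts to $Y'$ is good at any place. A good point has an analytic neighbourhood consisting of good points, since finite \'etale covers are constant on small polydiscs.

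\subsection{Locally good cycles}
\begin{prop}\label{index}
A subgroup of finite index of $\TT^j$ consists of symbols of locally good cycles.
\end{prop}
\begin{proof}
Put $N=K(\mu_p)$. Let $\mathcal Z$ be the free abelian group on the triples of level $j$ over extensions $L$ of $N$. It maps onto $\TT^j$. For each triple, choose $u\in U_\chi(L)$ such that the resulting closed point of $Y$ has residue field $L$. This gives a map $\mathcal Z\to Z_0(Y)$ compatible with symbols.

At a place $w$ above $S$ the class $\chi$ is trivial, so a triple gives a point of $P(L_w)$. We obtain a homomorphism
\[\mathcal Z\to\bigoplus_{v}\CH_0(P_{N_v})/n,\]
where $v$ runs over the places of $N$ above $S$. Its target is finite by Proposition \ref{local}. Elements of its kernel satisfy the condition of local goodness at $S$: push relations forward along $P\times\{u_0\}\to Y$. Let $\mathcal Z^\flat\subset\mathcal Z$ be the subgroup satisfying the condition outside $S$. It remains to show that $s(\mathcal Z^\flat)$ has finite index in $\TT^j$.

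Write the finite scheme $P^\Gamma_N$ as $\coprod\operatorname{Spec}N_\alpha$. It is killed by $p$. Let $\mathcal C_\alpha$ be the group of divisors of $N_\alpha$ prime to $S$, taken modulo $p$ and modulo divisors of elements which are $p$th powers above $S$. It is a quotient of a ray class group, hence finite.

Suppose that the character $\chi$ of a triple is ramified at $w$. Inertia acts trivially on the reduction of $P$, so $(x,y)$ has the same reduction as a unique point $c_w\in P^\Gamma(L_w)$. This point determines an index $\alpha$ and a place $\q$ of $N_\alpha$ with $N_{\alpha,\q}\subset L_w$. Represent $\chi_w$ by $b_w\in L_w^\times$ through Kummer theory. The sum over $w$ of the divisors $\operatorname{ord}_\q(N_{L_w/N_{\alpha,\q}}b_w)\,\q$ defines a homomorphism $\mathcal Z\to\bigoplus\mathcal C_\alpha$. Let $z$ be in its kernel. We show that $s(z)\in s(\mathcal Z^\flat)$. Adding an element of $p\mathcal Z$, we may assume that $z$ is effective. We count its ramified places with multiplicity.

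For each $\alpha$, choose $a_\alpha\in N_\alpha^\times$ which is a $p$th power above $S$ and has the given divisor modulo $p$ outside $S$. Consider the finitely many places $\q$ of $N_\alpha$ which lie above $S$, divide $a_\alpha$, or come from a ramified $w$. For each of them choose a monic separable polynomial $g_\q$, of a large degree independent of $\q$, whose roots have product $a_\alpha$:
\begin{itemize}
\item above $S$, its roots are $p$th powers in $N_{\alpha,\q}$;
\item otherwise, its factors are the minimal polynomials of the relevant $b_w$, chosen to generate $L_w$, and linear factors whose roots have valuation divisible by $p$.
\end{itemize}
By strong approximation there is a monic $g\in N_\alpha[t]$ with the same constant term, close to each $g_\q$ and integral at all other finite places.

Over $N_\alpha[t]/(g)$, take the Kummer character of $t$ and the constant point of $P^\Gamma$. Summing over $\alpha$ gives an element $z_0\in\mathcal Z$. Its ramified places match those of $z$, with the same data $(L_w,\chi_w,c_w)$. Moreover $s(z_0)=0$, since a $\Gamma$-fixed point has $p$ equal coordinates.

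Let $m\equiv1\pmod p$ be divisible by high powers of the residue characteristics of the ramified places. Let $[m]z$ be obtained by multiplying the points $(x,y)$ by $m$. It has the same symbol as $z$. At a ramified place, $m(x,y)$ is as close as we wish to $c_w$ in $P_\chi(L_w)$. Hence these two points have the same class in $\CH_0(P_{\chi,L_w})/n$, by local constancy \cite[Lemme 1.8]{Wit}. Thus $[m]z-z_0$ lies in $\mathcal Z^\flat$, and its symbol is $s(z)$.
\end{proof}

\subsection{A moving lemma}
\begin{lem}\label{moving}
Let $z$ be locally good. There exist a smooth projective curve $C$ with a morphism to $Y$, and a divisor $z'$ on $C$, such that:
\begin{enumerate}[(i)]
\item $C'=C\times_YY'$ is geometrically connected, and $o$ lifts to $C(k)$;
\item the image of $z'$ is congruent to $z$ modulo $R(Y)$;
\item for every finite $v$, the class of $z'$ in $\Pic(C_v)/n$ is a combination of good points.
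\end{enumerate}
\end{lem}
\begin{proof}
Put $r=\dim Y$. Let $\Sigma\supset S$ be a finite set of finite places outside which $z$ is supported on good points. We first approximate the local rational equivalences by a global one, and then choose a curve on which the error is divisible by $n$.

\emph{Step 1: local data.} For $v\in\Sigma$ write
\[z_v=z_v^g+nz_v''+\textstyle\sum\operatorname{div}(f_i),\]
with $z^g_v$ supported on good points and the $f_i$ functions on distinct proper curves. By Bertini, these curves lie in a reduced curve $C_{0,v}\subset Y_v$ cut out in $\overline Y_v$ by $r-1$ forms of large degree $d$. Extend the $f_i$ by $1$ on the other components. Write the resulting function as $h_1/h_2$, where $h_1,h_2$ are forms of degree $d'$ which vanish on no component. We take $d,d'$ independent of $v$, with $d'$ large and divisible by $n$. Let $W_v$ be the finite set formed by $o$, the supports of $z_v,z_v^g,z_v''$, and the zeros of $h_1h_2$ on $C_{0,v}$.

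Choose an affine open $Y_0\subset Y$, the complement of a hypersurface section of $\overline Y$, which contains all the $W_v$. For $w\in W_v$ choose disjoint neighbourhoods $\Omega_w$, each a closed unit polydisc over $k_v(w)$ with coordinates $y_1,\dots,y_r$ centred at $w$. We take their union to be a Weierstrass domain, so that regular functions on $Y_{0,v}$ are dense in its analytic functions. If $w$ is good, we take $\Omega_w$ to consist of good points.

Fix $\rho<1$ such that the binomial series for $(1+u)^{1/n}$ converges for $|u|\le\rho$ at every $v\in\Sigma$. There are finitely many \'etale $k_v(w)$-algebras $R$ of degree at most a given bound. We take as bound the sum of the degrees of all the finite schemes above. For each $R$, fix a generator $t_R$ of spectral norm less than $\rho$. Then there is $\delta\in(0,1)$ such that every element of $R$ of norm at most $\delta$ is a polynomial in $t_R$ with coefficients of norm less than $1$. This remains true after a small change of $t_R$.

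\emph{Step 2: approximation.} Approximate the equations of the $C_{0,v}$ by forms over $k$ which cut out a smooth proper curve $C_1\subset Y$. At almost all places every point of $C_1$ is good, because the $\Gamma$-torsor extends over a proper model. At each remaining place outside $\Sigma$, some form of degree $d'$ has only simple good zeros on $C_1$: take the norm of a general section of $\mathcal O(d'/n)$ on $C_1\times_YY'$.

Choose $h_1,h_2$ over $k$ close to these forms at those places, and close to the forms of Step 1 at $\Sigma$. Put $z_1=z-\operatorname{div}_{C_1}(h_1/h_2)$. Outside $\Sigma$, the cycle $z_1$ is supported on good points.

The schemes $C_1\cap\{h_i=0\}$ vary in finite flat families with their equations. So, for a close enough approximation, $z_{1,v}$ is supported in the polydiscs of radius $\delta$ in the $\Omega_w$. Its degree in $\Omega_w$ over $k_v(w)$ is the multiplicity of $w$ in $z_v^g+nz_v''$. In particular, this degree is divisible by $n$ if $w$ is not good.

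\emph{Step 3: the curve.} Let $Z$ be the reduced union of $o$ and the support of $z_1$. Choose $t\in\mathcal O(Z)$ close to $t_R$ on each $Z_v\cap\Omega_w=\operatorname{Spec}R$. It embeds $Z$ in $Y_0\times\mathbb A^1$. By the choice of $\delta$, the scheme $Z_v\cap\Omega_w$ lies on a disc
\[y_1=Q_{w,1}(t),\quad\dots,\quad y_r=Q_{w,r}(t),\qquad |t|\le1,\]
where the $Q_{w,i}$ are polynomials of norm less than $1$.

By density and weak approximation, there are $r$ regular functions on $Y_0\times\mathbb A^1$, vanishing on $Z$, which differ from the $y_i-Q_{w,i}(t)$ by less than $1$ on each $\Omega_w\times\{|t|\le1\}$. View them as forms of large bidegree on $\overline Y\times\mathbb P^1$, and perturb them generically among forms vanishing on $Z$. By Bertini they cut out a smooth curve $C\subset Y\times\mathbb P^1$ with $C'$ geometrically connected. Let $z'$ be the lift of $z_1$ to $C$. Then (i) and (ii) hold, and (iii) holds outside $\Sigma$.

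For $v\in\Sigma$, the curve $C_v$ meets $\Omega_w\times\{|t|\le1\}$ in a closed unit disc over $k_v(w)$ with coordinate $t$. A divisor of degree zero supported in $|t|\le\rho$ is the divisor of a ratio of monic polynomials. On the circle $|t|=1$ this ratio is within $\rho$ of $1$, so it is the $n$th power of a unit. Use this unit to glue trivial line bundles on the closed disc and on the complement of the open disc. By rigid GAGA, the divisor lies in $n\Pic(C_v)$. Hence, if $w$ is not good, the part of $z'$ near $w$ lies in $n\Pic(C_v)$. This proves (iii).
\end{proof}

\subsection{Generic triples}
\begin{defn}
A triple $(\chi,x,y)$ of level $j$ over $L$ is \emph{generic} if:
\begin{enumerate}[(G1)]
\item $L$ is linearly disjoint from $k_1$ over $k$, and $\chi$ is non-zero on $G_{Lk_1}$;
\item $\chi$ is unramified everywhere, and $x$ lifts to $\bA^{j+1}_\chi(L_w)$ for all $w$ above $S$;
\item $[L:\Q]\ge18$, and $L$ has at most $[L:\Q]/12$ places above $S$;
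\item above each $v\in S_0$, one completion of $L$ is $k_v$, one is $(k_v)_\eta$, and all the others contain $(k_v)_\omega$.
\end{enumerate}
\end{defn}

\begin{prop}\label{generic}
The symbol of a locally good cycle is a multiple of the symbol of a generic triple.
\end{prop}
\begin{proof}
Take $C$ and $z'$ from Lemma \ref{moving}, and regard $o,o'$ as points of $C,C'$. Fix a power $e\ge24|S|$ of $2$. For large $m$, consider the linear system
\[\mathcal L=|ez'+(em+3)o|.\]
Each of its members has symbol $e\,s(z)$. Let $\Sigma'\supset S$ be a finite set of finite places outside which all points of $C_v$ are good. For $v\in\Sigma'$ we construct a reduced divisor $D_v\in\mathcal L(k_v)$ made of good points.

We use the following remark. Let $k'/k_v$ be finite and let $D'$ be a divisor on $C'_{k'}$. For large $m$, a general member of $|D'+mo'|$ is reduced and embeds in $C_v$, away from any given finite set. The points of its image are good, and their residue fields contain $k'$.

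Let $v\in S$. Choose a reduced divisor $\Delta_v$ close to $3o$. If $v\in S_0$, it consists of $o$ and a point with residue field $(k_v)_\eta$; otherwise it consists of three rational points. If $\Delta_v$ is close enough to $3o$, its points are good and $3o-\Delta_v\in en\Pic(C_v)$. Good points and multiples of $n$ are push-forwards from $C'_v$. So
\[ez'+(em+3)o\sim\Delta_v+e\,f_*(D'+mo')\]
for some $D'$ independent of $m$. We obtain $D_v$ by applying the remark to an extension $k'$ of degree $e$ containing $(k_v)_\omega$.

Let $v\in\Sigma'\setminus S$. Modulo $n$, the class of $ez'+3o$ is an effective sum of good points. We may take them distinct by moving them slightly. The remaining class is a push-forward from $C'_v$, and we apply the remark with $k'=k_v$.

The universal divisor of $\mathcal L$ is a projective bundle over $C$, so its pull-back to $C'_{k_1}$ is integral. By Hilbert irreducibility with weak approximation \cite{Eke}, there is $D\in\mathcal L(k)$, close to every $D_v$, whose inverse image in $C'_{k_1}$ is integral. Thus $D=\operatorname{Spec}L$ is a closed point, and its triple satisfies (G1), (G2) and (G4). The number of places of $L$ above $S$ is at most $|S|(3+[L:k]/e)$. This gives (G3) for large $m$.
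\end{proof}

\section{Selmer groups of twists}\label{sec:selmer}
We fix a generic triple $(\chi,x,y)$ of level $j$ over $L$, and put $i=\lfloor j/2\rfloor$. Let $\kappa=\eta$ if $j$ is even and $\kappa=\eta\varepsilon$ if $j$ is odd. The isogenies $\bA^{2i+2}\to\bA^{2i}$, $\bA^{j+1}\to\bA^j$ and $B\otimes I^2\to\bB$, twisted by $\chi$, attach to $x$ and $y$ the Kummer classes
\[\xi\in H^1(L,A[p]\otimes\omega^{i+1}),\qquad \psi\in H^1(L,\F_p(\kappa\omega^{i+1})),\qquad \bar y\in H^1(L,B[p]\otimes\omega).\]
If $j$ is even, $\psi$ is the image of $\xi$ in the cohomology of the quotient line. If $j$ is odd, $\xi$ is the image of $\psi$ under the injection from the cohomology of the subline. By (G2), $\psi$ is unramified everywhere and trivial above $S$.

Throughout this section we assume $\psi\neq0$ and $\bar y\ne0$. We put $M=L_\omega L_\kappa$. The goal is the following statement.

\begin{prop}\label{points}
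There is a cocycle $\theta:G_L\to\Gamma$, non-trivial over $M$ and trivial above $S$, such that:
\begin{enumerate}[(a)]
\item some point $x'\in\bA^{2i}_{\chi+\theta}(M)$ has Kummer class $\xi$;
\item $y$ is in the image of the trace $\bB_\chi(M_\theta)\to\bB_\chi(M)$;
\item the trace $\bB_{\chi+\theta}(M_\psi)\to\bB_{\chi+\theta}(M)$ is onto.
\end{enumerate}
\end{prop}

\subsection{Local conditions, ranks and Frobenius elements}
Let $G$ be an abelian variety over a number field and let $\theta$ be a $\Z/p$-valued character. If $\tau$ denotes the generator of $\Z/p$, then $\tau-1$ is an isogeny of $G^{(\theta)}$ with kernel $G[p]$. Its local conditions are as follows (compare \cite[\S5]{MR07}).

\begin{lem}\label{conditions}
The Kummer condition of $\tau-1$ at a place $w$ equals that of multiplication by $p$ on $G$ if $\theta$ is trivial at $w$. Suppose that $w\nmid p$ and that $G$ has good reduction at $w$. Then the same holds if $\theta$ is unramified at $w$. If $\theta$ is ramified, the condition is the \emph{transverse} subspace $\theta\cup H^0(G[p])$.
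\end{lem}
\begin{proof}
If $\theta$ is trivial, the isogeny is isomorphic to the product of $p:G\to G$ and an isomorphism. In the unramified case both conditions consist of the unramified classes. In the ramified case the rational $p$-power torsion of $G^{(\theta)}$ is $H^0(G[p])$, and it generates the cokernel of $\tau-1$. Since $p\ge3$, a point $u$ of it can be divided by $\tau-1$ inside $\F_pu\otimes I$. Hence its Kummer class is $\pm\theta\cup u$.
\end{proof}

In particular, $\xi$ and $\bar y$ lie in the usual Selmer groups of the corresponding quadratic twists of $A$ and $B$. To \emph{modify} a Selmer structure at a place $q$ not above $S$, by a ramified local character $\vartheta_q$, is to replace the unramified condition by the transverse one. These two conditions are complementary Lagrangians.

\begin{lem}\label{parity}
Over $L_\omega$, the curves $A$ and $B$ have odd rank, and $B^\kappa$ has even rank. Their $p$-Selmer groups have dimensions of the same parities.
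\end{lem}
\begin{proof}
Let $\alpha$ be a character with $\alpha^2=1$. The local root number of $E_a^\alpha$ at a finite place $w$ is $\alpha_w(-1)$, except that it is $-1$ when $E_a$ is multiplicative and $\alpha_w=1$ \cite{Roh}. So, by the product formula, the root number of $E_a^\alpha$ over $L_\omega$ is $(-1)^c$, where $c$ counts the multiplicative places of $L$ with $\omega_w\ne1$ and $\alpha_w\in\{1,\omega_w\}$.

By (G4), exactly two multiplicative places of $E_a$ have $\omega_w\neq1$. For $\alpha=\eta$, only the one with completion $(k_v)_\eta$ is counted. For $\alpha=\eta\kappa\in\{1,\varepsilon\}$, both are counted. We conclude by (P1).
\end{proof}

Let $L_1$ be the extension of $Lk_1$ cut out by $\chi$. By (G1),
\[\mathcal G=\Gal(L_1/L)=(\Gamma\rtimes\{\pm1\})\times\{\pm1\}\times H,\]
where the two signs are $\omega$ and $\eta$. The middle factor is central, and its generator acts by $-1$ on $A[p]$ and $B[p]$.

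\begin{lem}\label{cheb}
Let $V$ be a finite $\F_p[\mathcal G]$-module whose simple quotients are quadratic twists of $B[p]$ or characters among $\eta,\eta\omega,\eta\varepsilon,\eta\varepsilon\omega$. Let $c:G_L\to V$ be a cocycle with non-zero class in every simple quotient of $V$. Then $G_L\to V\rtimes\mathcal G$ is onto.
\end{lem}
\begin{proof}
On each simple quotient $V'$, a central element of $\mathcal G$ acts by $-1$: take $(1,-1)\in H$ for the twists of $B[p]$, and the middle factor for the characters. So $H^1(\mathcal G,V')=0$, and the image of $c$ in $V'$ is non-zero on $G_{L_1}$. The submodule $c(G_{L_1})$ is therefore contained in no maximal submodule of $V$.
\end{proof}

By Chebotarev's theorem, we may thus prescribe both a Frobenius element in $\mathcal G$ and the value of $c$ on it.

\subsection{Coefficients in $A[p]$}
Call a place of $L$ outside $S$ an \emph{$A$-place} if its Frobenius has $\omega=\eta=\varepsilon=1$ and has order $3$ on $B[p]$.

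\begin{prop}\label{selA}
There are a finite set $Q_A$ of $A$-places and ramified characters $\vartheta_q$, for $q\in Q_A$, such that the Selmer group of $A[p]$ over $L_\omega$, modified above $Q_A$, is generated by $\xi$.
\end{prop}
\begin{proof}
Put $W^+=A[p]\otimes\omega^{i+1}$ and $W^-=W^+\otimes\omega$, with sublines $\ell^\pm$ and quotient lines $\ell'^\pm$. The four lines carry distinct non-trivial characters. The group in question is $\Sel^+\oplus\Sel^-$, where $\Sel^\pm\subset H^1(L,W^\pm)$. We keep this notation as places are added.

Give $\ell^\pm$ the inverse images of the local conditions, and $\ell'^\pm$ their images. These two structures are dual, and $\Sel(\ell^\pm)$ is the kernel of $\Sel^\pm\to H^1(L,\ell'^\pm)$. We claim that, before any modification,
\begin{equation}\label{imbalance}
\dim\Sel(\ell'^\pm)-\dim\Sel(\ell^\pm)\ge3.
\end{equation}
Put $d=[L:\Q]$, and let $\varphi$ be the isogeny with kernel $\ell^\pm$. By the Greenberg--Wiles formula, the difference is the sum over all places of $\dim\ker\varphi_w-\dim\operatorname{coker}\varphi_w$, where $\varphi_w$ is the map on $L_w$-points. The complex places contribute $d/2$. Places outside $S$ contribute $0$, and each place above $S$ prime to $p$ contributes at least $-2$.

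A place $w\mid p$ contributes $\log_p|\varphi'(0)|_w$, computed with N\'eron differentials, as one sees from Haar measures. The valuation of $\varphi'(0)$ is the sum of the valuations of the non-zero points of $\ker\varphi$ in the formal group. Its average over the $p+1$ lines of $E_1[p]$ is therefore $1/(p+1)$ times the valuation of $p$. As $G_F$ is transitive on lines, each line occurs equally often among the embeddings of $L$ above a given place of $F$. So the places above $p$ contribute $-d/(p+1)$ in all. By (G3), the total is at least $d/2-d/6-d/6\ge3$.

In each use of Lemma \ref{cheb} below, we include among the components of $c$ the class $\xi$ if $j$ is even, and $\psi$ if $j$ is odd. In both cases its module has a unique simple quotient, in which it becomes $\psi$. We prescribe the value $0$ for this component, so that $\xi$ stays in $\Sel^+$.

\emph{Step 1: parity.} By Lemma \ref{parity}, $\dim\Sel^++\dim\Sel^-$ is odd. If $\dim\Sel^+$ is even, modify at one $A$-place whose Frobenius is a non-trivial unipotent element on $A[p]$. By (S2), $\dim\Sel^+$ is now odd and $\dim\Sel^-$ is even. The left side of \eqref{imbalance} drops by at most $1$. From now on we only use $A$-places which act trivially on $A[p]$. They change neither the parities nor this difference. So $\dim\Sel(\ell'^\pm)\ge2$ throughout.

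\emph{Step 2: the sublines.} Suppose that some $\alpha$ in $\Sel(\ell^+)$ or $\Sel(\ell^-)$ is not a multiple of $\psi$. Choose $\beta^\pm\in\Sel(\ell'^\pm)$ which are not multiples of $\psi$. By Lemma \ref{cheb}, there is a place $q$ at which $\alpha,\beta^+,\beta^-$ are non-zero. Modify at $q$ by any ramified character.

A class in the new $\Sel(\ell^\pm)$ is orthogonal to $\beta^\pm_q$ by reciprocity. It is therefore unramified at $q$, hence trivial there. So both groups $\Sel(\ell^\pm)$ are replaced by subgroups, and $\alpha$ is removed. After finitely many steps they contain only multiples of $\psi$.

\emph{Step 3: the remaining classes.} Extend $\xi$ to a basis of $\Sel^+\oplus\Sel^-$ adapted to this decomposition. By Step 2, the images of the additional basis vectors in the groups $H^1(L,\ell'^\pm)$, together with $\psi$, are linearly independent. Since $W^\pm$ is non-split, Lemma \ref{cheb} applies to the whole basis.

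If there are additional vectors, then by parity two of them have the same sign $\sigma$. Choose $q$ at which their values form a basis of $W^\sigma$, while all other basis vectors vanish. By (S1), any modification at $q$ replaces $\Sel^\sigma$ by the kernel of localisation. Its dimension drops by $2$.

For the other sign, let $u$ be a non-zero unramified character of $G_{L_q}$ and let $\vartheta$ be a ramified one. The Lagrangian of (S1) meets $u\otimes W^{-\sigma}$ trivially. So it is $\{\vartheta\otimes w+u\otimes Tw\}$ for an endomorphism $T$ of $W^{-\sigma}$. Take $\vartheta_q=\vartheta+tu$, where $t\in\F_p$ is not an eigenvalue of $T$. Then $\Sel^{-\sigma}$ is unchanged. Repeating this step leaves only the line generated by $\xi$.
\end{proof}

\subsection{Coefficients in $B[p]$}
Call a place $q$ of $L$ outside $S$ a \emph{$B$-place} if it satisfies the following conditions: its Frobenius has $\omega=\varepsilon=1$ and $\eta=-1$, it acts on $B[p]$ as plus or minus a non-trivial unipotent element, $\chi$ is trivial at $q$, and $y\in p\,\bB_\chi(L_q)$.

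\begin{prop}\label{selB}
There is a finite set $Q_B$ of $B$-places such that the Selmer group of $B[p]$ over $M$, modified above $Q_B$ by any ramified characters, is generated by $\bar y$.
\end{prop}
\begin{proof}
Put $V=B[p]\otimes\omega$. The group is the sum of the Selmer groups over $L$ of the two pairs of modules $(V,V\otimes\omega)$ and $(V\otimes\kappa,V\otimes\kappa\omega)$. The four modules are absolutely simple and pairwise non-isomorphic. Let $r,r'$ be the dimensions of the Selmer groups of one pair, not counting the line generated by $\bar y$. By Lemma \ref{parity}, $r+r'$ is even.

At a $B$-place we have $\kappa=-1$. According to the sign of the Frobenius, one pair has no local cohomology. For each module of the other pair, $H^1(L_q,-)$ is a hyperbolic plane, and its two isotropic lines are the unramified and the transverse one. By (S1), modification lowers the dimension of the Selmer group by $1$ if this group has non-zero localisation at $q$, and raises it by $1$ otherwise. In both cases $\bar y$ stays in the group.

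The only simple quotient of $\bB_\chi[p]$ is $V$, and the Kummer class of $y$ modulo $p$ maps to $\bar y$ there. By Lemma \ref{cheb}, we can therefore choose a $B$-place which lowers each positive number among $r,r'$, and raises a zero to $1$. Since $r+r'$ is even, repetition leads to $r=r'=0$. We treat the two pairs in turn.
\end{proof}

\subsection{Points on the twists}
We need one more lemma, which turns a bound on a Selmer group into a statement on traces.

\begin{lem}\label{trace}
Let $\BB$ be an abelian variety over $M$ with an action of $\Z[\zeta]$, and let $\theta:G_M\to\Z/p$ be non-zero. Let $\mathcal S\subset H^1(M,\BB[p])$ be the Selmer group of $\tau-1$ on $\BB^{(\theta)}$. Suppose that $\mathcal S[\lambda]$ has order $p$ and that $\BB^{(\theta)}(M)$ has rank at least $(p-1)^2$. Then every point of $\BB(M)$ whose Kummer class lies in $\mathcal S$ is a trace from $M_\theta$.
\end{lem}
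\begin{proof}
The group $\mathcal S$ is killed by $\lambda^{p-1}$, so its order is at most $p^{p-1}$. The automorphism $\tau$ acts on $\BB^{(\theta)}$ as a primitive $p$th root of unity. Hence $\BB^{(\theta)}(M)/(\tau-1)$ has order at least $p^{p-1}$. So every element of $\mathcal S$ comes from a point.

The isogeny $(\mathrm{Tr},\tau-1):\mathrm{Res}_{M_\theta/M}\BB\to\BB\times\BB^{(\theta)}$ has kernel $\BB[p]$. Its connecting map is the sum of the two Kummer maps. Given $b\in\BB(M)$ with class in $\mathcal S$, choose $b'\in\BB^{(\theta)}(M)$ with the opposite class. Then $(b,b')$ lifts to $\BB(M_\theta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{points}]
Call a place of $L$ outside $S$ \emph{silent} if its Frobenius has $\omega=\varepsilon=1$, has $\eta=-1$, and has order $3$ on $B[p]$. A non-zero class in $H^1(L,\F_p(\omega\varepsilon))$ remains non-zero over $Lk_1$, since a central element of $\Gal(Lk_1/L)$ acts by $-1$. By Chebotarev's theorem, it is non-zero at infinitely many silent places.

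The module $\F_p(\omega\varepsilon)$ is the Cartier dual of $\Gamma$. By Poitou--Tate duality, any local classes for $\Gamma$ at a finite set of places containing those above $S$ come from a global class whose other ramified places are silent. We choose $\theta$ in this way so that it is trivial above $S$, satisfies $(\chi+\theta)_q=\vartheta_q$ for $q\in Q_A$, and is ramified at $Q_B$ and at one silent place. All its ramified places split in $L_\omega$.

At $B$-places and silent places, the local cohomology of $A[p]$ over $L_\omega$ vanishes. At $A$-places and silent places, that of $B[p]$ over $M$ vanishes.

(a) By Lemma \ref{conditions} and Proposition \ref{selA}, the $\lambda$-Selmer group of $A^{(\chi+\theta)}$ over $L_\omega$ is generated by $\xi$. By (P2) and Lemma \ref{parity}, this abelian variety has positive rank. So $\xi$ is the class of a point.

(b) Take $\BB=\bB_\chi$ in Lemma \ref{trace}. The variety $\BB^{(\theta)}$ is isogenous to $\prod_{a\in\F_p^\times}B^{(\chi+a\theta)}$. By (P2), each factor has positive rank over $L_\omega$, hence rank at least $p-1$.

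Since $B(M)[p]=0$, we have $H^1(M,\BB[p])[\lambda]=H^1(M,B[p])$. We compute the local conditions defining $\mathcal S[\lambda]$ by Lemma \ref{conditions}. Where $\theta$ is unramified, they are the usual conditions of $B$. Above $Q_B$ they are transverse, because $\chi$ is trivial there and so $\BB[\lambda]$ is locally a direct summand of $\BB[p]$. At the other ramified places the local cohomology is zero. By Proposition \ref{selB}, $\mathcal S[\lambda]$ has order $p$. The Kummer class of $y$ lies in $\mathcal S$, as it vanishes above $Q_B$. Lemma \ref{trace} now gives (b).

(c) Take $\BB=\bB_{\chi+\theta}$, and use the character $\psi$ of $G_M$ in place of $\theta$. It is trivial above $S$, and also above $Q_B$, since $H^1(L_q,\F_p(\kappa\omega^{i+1}))=0$ there. At the other bad places of $\BB$ the local cohomology is zero, and $\psi$ is unramified everywhere. So $\mathcal S$ is the $p$-Selmer group of $\BB$. Its $\lambda$-torsion has order $p$ by Lemma \ref{conditions} and Proposition \ref{selB}.

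Let $\gamma\in\Gal(M/L)$ be the element on which both $\omega$ and $\kappa\omega^{i+1}$ equal $-1$. It acts by $-1$ on each character $\chi+\theta+a\psi$. These characters are non-zero, being ramified. Their ramified places split in $M/M^\gamma$, because the decomposition groups lie in the kernel of $\omega$. By Lemma \ref{parity}, $B(M)$ has odd rank. By (P2), every isogeny factor $B^{(\chi+\theta+a\psi)}$ of $\BB^{(\psi)}$ has rank at least $p-1$ over $M$. Lemma \ref{trace} applies to all points of $\BB(M)$.
\end{proof}

\section{Finiteness}\label{sec:final}
\begin{prop}\label{step}
The symbol of a generic triple of level $j$ lies in $\TT^{j+1}$.
\end{prop}
\begin{proof}
We keep the notation of Section \ref{sec:selmer}. Base change to $M$ multiplies the symbol by $4$, so we may compute over $M$.

If $\psi=0$, then $x$ lifts to $\bA^{j+1}_\chi$. If $\bar y=0$, then $y=\lambda y_1$ and $\langle x,y\rangle=\langle(\zeta^{-1}-1)x,y_1\rangle$, which lies in $\TT^{j+2}$. So we may apply Proposition \ref{points}.

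By (b), $y$ is the trace of a point $\tilde y\in\bB_\chi(M_\theta)$. Over $M_\theta$, the twists by $\chi$ and by $\chi+\theta$ coincide. There $x$ and $x'$ have the same Kummer class, so $x-x'$ lifts to $\bA_\chi^{2i+2}$, and $2i+2\ge j+1$. Let $y'\in\bB_{\chi+\theta}(M)$ be the trace of $\tilde y$ for the second twist. By (c), $y'$ is the trace of a point $y''\in\bB_{\chi+\theta}(M_\psi)$. Modulo $\TT^{j+1}$, the projection formula gives
\[\langle x,y\rangle_{M,\chi}=\langle x,\tilde y\rangle_{M_\theta,\chi}\equiv\langle x',\tilde y\rangle_{M_\theta,\chi+\theta}=\langle x',y'\rangle_{M,\chi+\theta}=\langle x',y''\rangle_{M_\psi,\chi+\theta}.\]
Over $M_\psi$ the class $\psi$ vanishes, so $x'$ lifts to $\bA^{j+1}_{\chi+\theta}$. Since $\chi+\theta$ is trivial above $S$, the last symbol lies in $\TT^{j+1}$.
\end{proof}

\begin{thm}\label{main}
Let $E_1,E_2$ be elliptic curves with non-integral $j$-invariants over a number field $F$, whose Tate--Shafarevich groups are finite over every finite extension of $F$. Let $p\ge5$ be a prime above which both curves have good reduction. Suppose that the image of $G_F$ in $\GL(E_1[p])\times\GL(E_2[p])$ consists of all pairs with equal determinants. Then $\CH_0(E_1\times E_2)/p^r$ is finite for all $r$.
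\end{thm}
\begin{proof}
By Propositions \ref{index}, \ref{generic} and \ref{step}, each quotient $\TT^j/\TT^{j+1}$ is finite. By Lemma \ref{ends}, $\TT$ is finite, and hence so is $T(E_1,E_2)/p$. Together with the Mordell--Weil theorem for $E_1$ and $E_2$, this gives the case $r=1$. The general case follows by induction on $r$.
\end{proof}

\begin{cor}\label{k3}
Let $E_1,E_2$ be geometrically non-isogenous elliptic curves with non-integral $j$-invariants over $F$, whose Tate--Shafarevich groups are finite over every finite extension. Let $X/F$ be a smooth projective surface which receives a dominant rational map from $E_1\times E_2$ over $\overline F$. Then there is an integer $N\ge1$ such that $\CH_0(X)/n$ is finite for all $n$ prime to $N$.
\end{cor}
\begin{proof}
The map is defined over a finite extension $F'$ of $F$. By birational invariance of $\CH_0$, it induces a homomorphism $\CH_0((E_1\times E_2)_{F'})\to\CH_0(X)$ whose cokernel has finite exponent. The two curves have no complex multiplication. By \cite[\S6]{Serre} and Faltings' isogeny theorem \cite{Fal}, they satisfy the hypotheses of Theorem \ref{main} over $F'$ for almost all $p$.
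\end{proof}

This applies to the Kummer surface of $E_1\times E_2$ and to every abelian surface geometrically isogenous to $E_1\times E_2$.

\end{document}
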